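\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\ra}{\rightarrow}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
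\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Tr}{Tr}

\title[Curves determined by the isogeny class of their Jacobian]{On curves over number fields determined by the isogeny class of their Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $g\geq 4$, a density one set of hyperelliptic curves $C$ of genus $g$ over $\Q$ has the following property: $C$ is the only complex curve, of any positive genus, whose Jacobian is isogenous to a power of $J(C)$. Curves over number fields with this property are Zariski dense in $M_g$. In particular there are Jacobians over $\Qb$ isogenous to no other Jacobian, which answers a question of de Gaay Fortman over $\Qb$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the extent to which a curve can be recovered from the isogeny class of its Jacobian. Bardelli and Pirola \cite{BP} proved that the Jacobian of a very general complex curve of genus $g\geq 4$ is isogenous to no other Jacobian. Their theorem was extended in \cite{Ma,MNP,NP}, and then to powers by de Gaay Fortman and Schreieder \cite{GS}. Let us call a complex curve $C$ \emph{solitary} if every curve of positive genus whose Jacobian is isogenous to a power of $J(C)$ is isomorphic to $C$. By \cite{GS}, a very general curve and a very general hyperelliptic curve of genus $g\geq 4$ are solitary.

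These theorems discard countably many subvarieties of the moduli space, so they say nothing about curves over $\Qb$. The same difficulty arises in the question of Katz and Oort on abelian varieties isogenous to no Jacobian, solved over $\Qb$ in \cite{CO,Ts,MZ}. De Gaay Fortman asked the more restrictive question whether one can find a Jacobian that is isogenous to no other Jacobian. It is recorded by Lam and Shankar \cite[Section 1.1]{LS}, who show that an ordinary Jacobian with big monodromy over $\overline{\F_p(t)}$ is isogenous to only finitely many Jacobians. Over $\Qb$, the analogous finiteness for Hodge generic Jacobians follows from \cite{RY}. As far as we know, no curve over $\Qb$ had been shown to be determined by the isogeny class of its Jacobian. We prove:

\begin{theoA}
Let $g\geq 4$.
\begin{enumerate}
\item[(i)] Order the polynomials $f\in\Z[x]$ of degree $2g+2$ by the largest absolute value of their coefficients. Those for which $y^2=f(x)$ is a solitary curve of genus $g$ have density one.
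\item[(ii)] There is an integer $d$ such that the solitary curves defined over number fields of degree $d$ are Zariski dense in $M_g$.
\end{enumerate}
\end{theoA}

The bound on $g$ is sharp: for $g\leq 3$ the Jacobians form an open subset of the moduli space $A_g$ of principally polarized abelian varieties, and every isogeny class is dense in $A_g$.

Neither the genus of the second curve, nor its field of definition, nor the degree of the isogeny is bounded a priori. Our main tool bounds them all. Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$. We say that $A$ has \emph{level} $N$ if the image of $\Gal(\Qb/K)$ in $\GSp_{2g}(\Zh)$ contains the kernel of $\Sp_{2g}(\Zh)\ra\Sp_{2g}(\Z/N)$. A finite place is \emph{admissible} if the geometric semi-abelian reduction of $A$ has non-zero toric part and non-zero abelian part, and all simple factors of the latter have dimension at least $3$.

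\begin{theoB}
There is an absolute constant $c_0\in\Z_{>0}$ with the following property. Let $A$ be a principally polarized abelian variety of level $N$ over a number field, with two admissible places of different residue characteristics.
\begin{enumerate}
\item[(i)] If $D$ is a complex curve and $J(D)$ is isogenous to $A^k$, then there is an isogeny $J(D)\ra A^k$ whose kernel is killed by $c_0N^{12}$.
\item[(ii)] Up to isomorphism, only finitely many complex curves have Jacobian isogenous to a power of $A$.
\end{enumerate}
\end{theoB}

The bound in (i) does not depend on the height of $A$, on the number field, or on $k$.

Here is the plan of the proof. At a place of bad reduction, the extension classes of a generalized Jacobian lie on the difference surfaces $Z-Z$ of the components $Z$ of the normalized special fibre. The idea of comparing these classes across an isogeny is due to Bardelli and Pirola, and it is also used in \cite{Ma,GS}. In those papers the node moves in a family, whereas here the special fibre is a single curve over a finite field. We move the curve $D$ instead, by Galois conjugation. For suitable conjugates the abelian part of the reduction stays the same, and the extension class runs through a coset of a finite subgroup (Section \ref{subsec:conj}). Such a subgroup has bounded exponent, uniformly in the genus (Section \ref{sec:diff}). This forces the Tate module of $J(D)$ to be close to that of $A^k$ (Section \ref{subsec:tate}). A place of good reduction then bounds $k$ (Section \ref{subsec:genus}). Only finitely many algebraic conditions remain, and they are non-trivial by \cite{GS} (Section \ref{subsec:conclusion}).

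In the last section we treat curves of level $1$ and isogenies with $k=1$. There we obtain a criterion which has no exceptional set and does not use any result on very general curves (Theorem \ref{teo:criterion}). It applies to a density one set of plane curves of any even degree at least $6$.

\section{Notations and preliminaries}

Curves are smooth, projective and geometrically connected, unless they are called stable. We fix $\Qb\subset\C$ and a compatible system of roots of unity, and we omit Tate twists. We write $T_\ell$ for the $\ell$-adic Tate module, $V_\ell=T_\ell\otimes\Q$, and $\End^0=\End\otimes\Q$. Homomorphisms of abelian varieties are taken over the algebraic closure. Densities in $\PP^r(\Q)$ refer to the usual height.

If $A$ is defined over $\Qb$ and $J(D)$ is isogenous to $A^k$, then $J(D)$ and its polarization are defined over $\Qb$. By the Torelli theorem, so is $D$. If $A$ has some level $N$, then $\End(A)=\Z$, because every endomorphism commutes with an open subgroup of $\Sp_{2g}(\Z_\ell)$.

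The next two results are used only in Section \ref{subsec:conclusion}.

\begin{theorem}[{\cite[Theorem 1.1]{GS}}]
\label{teo:GS}
Let $g\geq 4$. A very general point of an irreducible subvariety of $M_g$ containing the hyperelliptic locus represents a solitary curve.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{Zy}}]
\label{teo:Zy}
Let $\mathcal{A}$ be an abelian scheme over a non-empty open subset $U\subset\PP^r_\Q$, and let $\rho$ be the representation of $\pi_1(U)$ on its adelic Tate module. There is a constant which, for all $u\in U(\Q)$ in a set of density one, bounds the index in $\rho(\pi_1(U))$ of the image of the Galois representation of $\mathcal{A}_u$.
\end{theorem}

\subsection{Semi-abelian varieties}

Let $\kappa$ be an algebraically closed field and $\ell$ a prime invertible in $\kappa$. An extension $1\ra T\ra S\ra B\ra 0$ of an abelian variety by a torus is classified by a homomorphism
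\[
c_S\colon X^*(T)\ra B^\vee(\kappa)
\]
from the character group of $T$. The Weil pairing identifies $B^\vee[\ell^\infty]$ with $\Hom(T_\ell B,\Q_\ell/\Z_\ell)$.

\begin{lemma}
\label{lem:baer}
Let $S$ and $S'$ be extensions of $B$ by $T$, and let $\psi\in\Hom(S,S')\otimes\Z[1/\ell]$ induce the identity on $T$ and on $B$. Identify $V_\ell S$ with $V_\ell S'$ by $\psi$. For $\bar m\in T_\ell B$ choose lifts $m\in T_\ell S$ and $m'\in T_\ell S'$, so that $m'-m\in V_\ell T$. Then, for each $\chi\in X^*(T)$, the point $c_{S'}(\chi)-c_S(\chi)$ belongs to $B^\vee[\ell^\infty]$. Up to a universal sign, it corresponds to the character
\[
\bar m\mapsto\chi(m'-m)\in\Q_\ell/\Z_\ell.
\]
\end{lemma}
\begin{proof}
Pushing out by $\chi$, we may assume $T=\Gm$. The difference of the two classes is the class of the extension $S''=(S\times_BS')/\Gm$, where $\Gm$ is embedded diagonally. Choose $a$ such that $\theta=\ell^a\psi$ is a homomorphism. The map $x\mapsto(\ell^ax,\theta x)$ from $S$ to $S\times_BS'$ descends to a homomorphism $j\colon B\ra S''$ lifting multiplication by $\ell^a$. Hence $S''$ is the push-out of
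\[
0\ra B[\ell^a]\ra B\xrightarrow{\ell^a}B\ra 0
\]
along $j\colon B[\ell^a]\ra\Gm$. Its class is therefore the point of $B^\vee[\ell^a]$ that corresponds to this character, up to the sign convention for the Weil pairing. Finally, let $x$ be the class of $\ell^{-a}m$ in $V_\ell S/T_\ell S=S[\ell^\infty]$. Then $\ell^ax=0$, and $\theta x$ is the class of $m$, or equivalently of $m-m'$, in $V_\ell S'/T_\ell S'$.
\end{proof}

\subsection{Reduction of Jacobians}
\label{subsec:reduction}

Fix a place of $\Qb$ with residue field $\kappa=\overline{\F}_p$, and a prime $\ell\neq p$. For the following facts we refer to \cite[Expos\'e IX]{SGA7} and \cite[Chapters II and III]{FC}.

Every abelian variety $Y$ over $\Qb$ has a semi-abelian reduction
\[
1\ra T\ra Y_0\ra B\ra 0
\]
over $\kappa$, which is functorial in $Y$. There are functorial inclusions with torsion-free cokernels $T_\ell T\subset T_\ell Y_0\subset T_\ell Y$. The corresponding subspaces $V^t\subset V^f$ of $V_\ell Y$ are orthogonal complements for the Weil pairing $e$ of any polarization. A polarization of $Y$ induces a polarization of $B$, whose Weil pairing is the form induced by $e$ on $V^f/V^t$. It also induces a positive definite form on $X^*(T)\otimes\Q$, the monodromy pairing. A quasi-isogeny that preserves polarizations preserves both structures.

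If the polarization of $Y$ is principal, so is that of $B$, and $y\mapsto e(y,\cdot)$ is a surjection
\begin{equation}
\label{eq:represent}
T_\ell Y\ra\Hom(T_\ell T,\Z_\ell)=X^*(T)\otimes\Z_\ell
\end{equation}
with kernel $T_\ell Y_0$. We say that $y$ \emph{represents} its image.

Now let $Y=J(D)$, where $D$ has genus at least $2$ and stable reduction $D_0$. Let $Z_i$ be the normalizations of the components of $D_0$. Then $Y_0=\Pic^0(D_0)$ and $B=\prod J(Z_i)$, with the product polarization, which we use to identify $B$ and $B^\vee$. The lattice $X^*(T)$ is the group of integral cycles on the dual graph of $D_0$. The monodromy pairing is $(\chi,\chi')=\sum_j l_j\chi_j\chi'_j$, where $j$ runs over the edges and $l_j>0$ is the thickness of the corresponding node. Up to a universal sign, the extension class is
\begin{equation}
\label{eq:extclass}
c(\chi)=\Big[\sum_j\chi_j(P_j-Q_j)\Big],
\end{equation}
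where $P_j,Q_j$ are the two points over the $j$-th node (see \cite[Proposition 10.2]{OS}).

\subsection{Abelian varieties over finite fields}

\begin{defin}
Let $R>0$. An abelian variety $B$ of dimension $h$ over a finite field is \emph{$R$-sparse} if $F=\End^0(B)$ is a field of degree $2h$, and every algebraic integer of $F$ whose conjugates all have absolute value at most $R$ belongs to $\Z$.
\end{defin}

Such a variety is geometrically simple. As in \cite{Ch}, the property can be forced by a congruence condition on Frobenius.

\begin{lemma}
\label{lem:frob}
Given $h\geq 1$ and $R>0$, there are infinitely many primes $\ell$ for which some $\gamma\in\Sp_{2h}(\F_\ell)$ has the following property. If $B$ is an $h$-dimensional abelian variety over a finite field of characteristic different from $\ell$, and its Frobenius acts on $B[\ell]$ with the characteristic polynomial of $\gamma$, then $B$ is $R$-sparse.
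\end{lemma}
\begin{proof}
There are finitely many algebraic integers of degree at most $2h$ with all conjugates bounded by $R$. Let $\ell$ be a large prime that splits completely in the field they generate.

The Galois group of the finite field acts through a finite group on the lattice $\End(B)$, of rank at most $4h^2$. So there is an integer $a>0$, depending only on $h$, such that the $a$-th power of the Frobenius endomorphism $\alpha$ is central in $\End(B)$.

Let $\zeta\in\F_{\ell^{2h}}$ have order $\ell^h+1$. Multiplication by $\zeta$ preserves a non-degenerate skew-hermitian form on $\F_{\ell^{2h}}$, hence also its trace to $\F_\ell$. It thus defines an element $\gamma\in\Sp_{2h}(\F_\ell)$. A power of $\zeta$ lying in $\F_{\ell^h}$ is $\pm1$, and every other proper subfield has at most $\ell^{2h/3}$ elements. Since $\zeta^a$ has order at least $(\ell^h+1)/a$, it generates $\F_{\ell^{2h}}$ when $\ell$ is large.

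The characteristic polynomial of $\alpha^a$ is then irreducible modulo $\ell$. Hence $\Q(\alpha^a)$ is a field of degree $2h$ in which $\ell$ is inert. It equals $\End^0(B)$, because the commutant of $\alpha^a$ on $V_\ell B$ has dimension $2h$. Its only subfield in which $\ell$ splits completely is $\Q$, so $B$ is $R$-sparse.
\end{proof}

\section{Difference surfaces}
\label{sec:diff}

In this section the ground field $\kappa$ is algebraically closed, of any characteristic. For a curve $Z$ we set
\[
Z-Z=\{[P-Q] : P,Q\in Z\}\subset J(Z),
\]
and for a product of Jacobians $B=\prod J(Z_i)$ we set $\Sigma(B)=\prod(Z_i-Z_i)$.

The subset $\Sigma(B)$ depends only on the principally polarized abelian variety $B$. Indeed, the decomposition of $B$ into indecomposable polarized factors is unique. In genus $1$ we have $Z-Z=J(Z)$. In higher genus, every isomorphism of polarized Jacobians is induced, up to sign, by an isomorphism of curves \cite[Appendix]{La}.

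A non-zero vector $\chi$ of a Euclidean lattice is \emph{indecomposable} if it is not a sum $\chi'+\chi''$ of non-zero lattice vectors with $(\chi',\chi'')\geq 0$. In such a sum both terms are shorter than $\chi$, so the indecomposable vectors generate the lattice. Their relation with the circuits of a graph is well known (cf.\ \cite{BHN}).

\begin{lemma}
\label{lem:circuit}
For the reduction of a Jacobian, as in Section \ref{subsec:reduction}, every indecomposable $\chi\in X^*(T)$ satisfies $c(\chi)\in\Sigma(B)$.
\end{lemma}
\begin{proof}
Orient the edges so that all $\chi_j\geq 0$. The support of the non-zero cycle $\chi$ contains a directed circuit $\chi'$ without repeated vertices. The coefficients of $\chi-\chi'$ are non-negative, so $(\chi',\chi-\chi')\geq 0$ and $\chi=\chi'$. The divisor in \eqref{eq:extclass} therefore restricts on each $Z_i$ to zero or to a difference of two points.
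\end{proof}

Put $q_0=1296^3$.

\begin{prop}
\label{prop:coset}
Let $Z$ be a curve such that $J(Z)$ has no abelian subvariety of dimension $1$ or $2$. If $Z-Z$ contains a coset of a finite cyclic subgroup $H$, then $|H|\leq q_0$.
\end{prop}
\begin{proof}
Let $h$ be the genus of $Z$; we may assume $h\geq 3$.

\medskip

\emph{Case I: $h\leq 9$.}

\noindent The set $W=\{x : x+H\subset Z-Z\}$ is closed, non-empty and stable under $H$. Its stabilizer is the closed subgroup
\[
G=\{s : s+W\subset W\}=\bigcap_{x\in W,\ a\in H}\big((Z-Z)-x-a\big).
\]
It contains $H$ and has dimension at most $2$, so it is finite. Embed $J(Z)$ by $|3\Theta|$. Every translate of $Z-Z$ is a surface of degree at most $9\cdot 2h(h-1)\leq\delta:=1296$, and is therefore cut out, as a set, by hypersurfaces of degree $\delta$. So $G$ is the base locus, on one such translate, of a linear system of hypersurfaces of degree $\delta$. Two general members meet that surface in a finite set, and B\'ezout's theorem gives $|G|\leq\delta^3$.

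\medskip

\emph{Case II: $h\geq 10$.}

\noindent Let $a$ generate $H$. Write the points of the coset as $x+ia=[\delta_i]$, where $\delta_i=P_i-Q_i$ and $i\in\Z$. Then $\delta_{i+1}-2\delta_i+\delta_{i-1}$ is the divisor of a function of degree at most $4$. If all such functions on $Z$ are constant, then $\delta_i=\delta_0+i(\delta_1-\delta_0)$ for all $i$. This forces $\delta_1=\delta_0$ and $a=0$.

Otherwise let $t$ be a non-constant function of least degree $d$, so that $2\leq d\leq 4$. We claim that every non-constant function $f$ of degree at most $4$ lies in $\kappa(t)$. Write $\kappa(t,f)=\kappa(Z')$ and let $d'$ be the degree of $Z\ra Z'$. By the genus formula on $\PP^1\times\PP^1$, the genus of $Z'$ is at most $(4/d'-1)^2$. Since $h\geq 10$, we have $d'\geq 2$, and so $Z'$ has genus at most $1$. It is not elliptic, because $J(Z)$ contains no elliptic curve. Thus $Z'$ is rational, and the minimality of $d$ gives $d'=d$. This proves the claim.

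It follows that $\delta_i-\delta_0-i(\delta_1-\delta_0)$ is the pull-back under $t$ of a divisor on $\PP^1$. Let $\Phi$ be the union of the fibres of $t$ through $P_0,Q_0,P_1,Q_1$. On any other fibre, $\delta_i$ restricts to an integral multiple of that fibre. As $d\geq 2$, either $\delta_i=0$ or both $P_i$ and $Q_i$ lie in $\Phi$. Since $|\Phi|\leq 16$, we get $|H|\leq 16^2$.
\end{proof}

\section{Main theorems}
\label{sec:main}

In this section we prove Theorems B and A. We begin with the notation for Sections \ref{subsec:conj} and \ref{subsec:tate}.

Let $(A,\lambda)$ be a principally polarized abelian variety of level $N$ over a number field $K$. Let $D$ be a curve over $\Qb$ such that $J=J(D)$ is isogenous to $A^k$, with $k\geq 1$. Since $\End(A)=\Z$, the group $\Hom(J,A)$ is free of rank $k$. A basis of it gives an isogeny
\[
\varphi=(\varphi_1,\ldots,\varphi_k)\colon J\ra A^k.
\]
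The principal polarization of $J$ is the pull-back of $\lambda\otimes\beta$, for a positive definite symmetric form $\beta$ on $\Q^k$.

Fix a prime $\ell$ and let $\ell^n$ be the exact power of $\ell$ dividing $N$. Put $\Lambda=T_\ell A$, $V=V_\ell A$ and $E=\Q_\ell^k$, and write $\pr{\cdot}{\cdot}$ for the Weil pairing on $V$. By means of $\varphi$ we identify $V_\ell J$ with $V\otimes E$, and $T_\ell J$ with a lattice
\[
L\subset\Lambda\otimes\Z_\ell^k.
\]
This lattice is self-dual for $e=\pr{\cdot}{\cdot}\otimes\beta$. Endomorphisms of $V$ act on $V\otimes E$ through the first factor. For $y=\sum y_i\otimes\xi_i\in V\otimes E$ and $w\in V$ we set $y(w)=\sum\pr{y_i}{w}\xi_i\in E$, so that
\begin{equation}
\label{eq:contract}
e(y,w\otimes\xi)=\beta(y(w),\xi).
\end{equation}

Let $\Gamma\subset\Sp(\Lambda)$ be the group of elements congruent to $1$ modulo $\ell^n$. For each $s\in\Gamma$ there is $\sigma\in\Gal(\Qb/K)$ acting as $s$ on $\Lambda$ and trivially on $T_{\ell'}A$ for all $\ell'\neq\ell$. The conjugate pair $(D^\sigma,\varphi^\sigma)$ satisfies the same hypotheses as $(D,\varphi)$, with the same $A$ and the same $\beta$. Its lattice at $\ell$ is $sL$, and its lattices at the other primes are those of $(D,\varphi)$.

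\subsection{Extension classes of conjugate Jacobians}
\label{subsec:conj}

Fix a place of $\Qb$ of residue characteristic different from $\ell$. Let $V^t\subset V^f\subset V$ be the subspaces attached to $A$, and let $\Lambda^t\subset\Lambda^f$ be their intersections with $\Lambda$. Let $T$, $B$ and $c$ be the torus, the abelian part and the extension class of the reduction $J_0$. By functoriality $V_\ell B=(V^f/V^t)\otimes E$. For $x\in V^f\otimes E$ we write $[x]$ for its image in $V_\ell B/T_\ell B=B[\ell^\infty]$.

\begin{prop}
\label{prop:conj}
Let $\chi\in X^*(T)$ be indecomposable, and let $y\in L$ represent $\chi$. Then
\[
c(\chi)+[z\otimes y(w)]\in\Sigma(B)\qquad\text{for all }w\in\Lambda^t,\ z\in\ell^n\Lambda^f.
\]
\end{prop}
\begin{proof}
Since $\pr{w}{z}=0$, the formula
\[
s(x)=x+\pr{x}{w}z+\pr{x}{z}w
\]
defines an element of $\Gamma$. It preserves $V^f$ and acts trivially on $V^t$ and on $V^f/V^t$. Choose $\sigma$ as above, and consider the quasi-isogeny
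\[
\psi=(\varphi^\sigma)^{-1}\varphi\colon J\ra J^\sigma=J(D^\sigma).
\]
It preserves the principal polarizations and is an isomorphism on $T_{\ell'}$ for every $\ell'\neq\ell$. In particular $\psi$ and $\psi^{-1}$ become homomorphisms after multiplication by a power of $\ell$.

Let $J'_0$ be the reduction of $J^\sigma$ at our fixed place, with torus $T'$, abelian part $B'$ and extension class $c'$. Inside $V\otimes E$ we have
\[
T_\ell J'_0=sL\cap(V^f\otimes E)=s(T_\ell J_0).
\]
Hence $\psi$ induces isomorphisms $T_\ell T\simeq T_\ell T'$ and $T_\ell B\simeq T_\ell B'$. As $\psi$ and $\psi^{-1}$ have no denominators away from $\ell$, it induces isomorphisms $T\simeq T'$ and $B\simeq B'$. These respect the monodromy pairings and the polarizations, and we treat them as identifications. Thus $\chi$ is indecomposable for $D^\sigma$ too, and $\Sigma(B')=\Sigma(B)$. Lemma \ref{lem:circuit}, applied to $D^\sigma$, gives $c'(\chi)\in\Sigma(B)$.

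We compute $c'(\chi)$ by Lemma \ref{lem:baer}. For $m\in T_\ell J_0$ we can take $m'=s(m)=m+w\otimes m(z)$. By \eqref{eq:contract},
\[
\chi(m'-m)=e\big(y,w\otimes m(z)\big)=\beta\big(y(w),m(z)\big)=e\big(m,z\otimes y(w)\big).
\]
Therefore $c'(\chi)=c(\chi)\pm[z\otimes y(w)]$, with a sign independent of $z$. Replacing $z$ by $-z$ if necessary, we obtain the statement.
\end{proof}

\subsection{The Tate module}
\label{subsec:tate}

Let $\ell^b$ be the largest power of $\ell$ not exceeding $q_0$; thus $b=0$ for $\ell>q_0$. For $w\in V$ define $\nu_w\in\End(V)$ by $\nu_w(x)=\pr{x}{w}w$.

\begin{prop}
\label{prop:transv}
Suppose that the place fixed in Section \ref{subsec:conj} is admissible. Then $\ell^{2n+2b}\nu_w(L)\subset L$ for all $w\in\Lambda^t$.
\end{prop}
\begin{proof}
The variety $B=\prod J(Z_i)$ is isogenous to a power of the abelian part of the reduction of $A$. So it has no abelian subvariety of dimension $1$ or $2$.

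Let $y\in L$ represent an indecomposable character. By Proposition \ref{prop:conj}, a coset of the $\ell$-group $\{[z\otimes y(w)] : z\in\ell^n\Lambda^f\}$ lies in $\Sigma(B)$. Projecting to each $J(Z_i)$ and applying Proposition \ref{prop:coset}, we see that this group is killed by $\ell^b$. In other words,
\begin{equation}
\label{eq:integral}
\ell^{n+b}\,z\otimes y(w)\in T_\ell J_0+V^t\otimes E\qquad\text{for all }z\in\Lambda^f.
\end{equation}
The vector $y(w)$ depends only on the image of $y$ under \eqref{eq:represent}, and it does so linearly. Since the indecomposable characters generate $X^*(T)$, formula \eqref{eq:integral} holds for all $y\in L$.

The form $e$ takes integral values on $T_\ell J_0+V^t\otimes E$. The lattice $\Lambda^f/\Lambda^t$ is non-zero and unimodular, so there are $z,z'\in\Lambda^f$ with $\pr{z}{z'}=1$. Pairing the elements \eqref{eq:integral} attached to $(z,y)$ and to $(z',y')$, we find
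\[
\ell^{2n+2b}\beta\big(y(w),y'(w)\big)\in\Z_\ell\qquad\text{for all }y,y'\in L.
\]
By \eqref{eq:contract}, $\beta(y(w),y'(w))=e(y',\nu_w(y))$. The statement follows because $L$ is self-dual.
\end{proof}

\begin{proof}[Proof of Theorem B \textup{(i)}]
For a given $\ell$, use an admissible place of residue characteristic different from $\ell$. Let $\mathcal{R}\subset\End(V)$ be the $\Z_\ell$-algebra of endomorphisms that preserve $L$, and choose a primitive vector $w\in\Lambda^t$. Proposition \ref{prop:transv} applies to all the conjugate lattices $s^{-1}L$ with $s\in\Gamma$, and $s\nu_ws^{-1}=\nu_{sw}$. Hence
\[
\ell^{2n+2b}\nu_{w'}\in\mathcal{R}\qquad\text{for all }w'\in\Gamma w.
\]

If $n=0$, the orbit $\Gamma w$ consists of all primitive vectors. If $n>0$, it contains $w+\ell^nz$ for every $z\in\Lambda$. Indeed, when $\pr{w}{z}$ is a unit one applies the transvection $1+\ell^n\pr{w}{z}^{-1}\nu_z$. Otherwise $z$ is a sum of two vectors that pair with $w$ to a unit, and one applies two such transvections in turn. Since
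\[
\nu_{w+\ell^nz}+\nu_{w-\ell^nz}-2\nu_w=2\ell^{2n}\nu_z,
\]
in both cases we get $\mu\nu_z\in\mathcal{R}$ for all $z\in\Lambda$, where $\mu=2\ell^{4n+2b}$.

Let $x,x'\in\Lambda$ be primitive. As $\Lambda/\ell\Lambda$ is not a union of two hyperplanes, there is $z\in\Lambda$ such that $\pr{x}{z}$ and $\pr{z}{x'}$ are units. Then $\nu_{x'}\nu_z\nu_x$ is a unit multiple of $\pr{\cdot}{x}x'$. These maps span $\End(\Lambda)$, so $\mu^3\End(\Lambda)\subset\mathcal{R}$.

The $\End(\Lambda)$-module generated by $L$ has the form $\Lambda\otimes L'$ with $L'\subset\Z_\ell^k$. If $L'\neq\Z_\ell^k$, some $\sum a_i\varphi_i$, with integers $a_i$ not all divisible by $\ell$, maps $T_\ell J$ into $\ell\Lambda$. It is then divisible by $\ell$ in $\Hom(J,A)$, which is impossible because the $\varphi_i$ form a basis. Thus $L'=\Z_\ell^k$ and
\[
\mu^3(\Lambda\otimes\Z_\ell^k)\subset L.
\]
So the $\ell$-part of $\ker\varphi$ is killed by $8\ell^{12n+6b}$. This proves the statement with $c_0=8\operatorname{lcm}(1,\ldots,q_0)^6$.
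\end{proof}

\subsection{Bounding the genus}
\label{subsec:genus}

For positive integers $g$ and $M$ we set $R(g,M)=2g\,(2g)!\,M$.

\begin{prop}
\label{prop:genus}
Let $A$ be a principally polarized abelian variety of dimension $g\geq 2$ over a number field, with $\End(A)=\Z$. Suppose that $A$ has good and $R(g,M)$-sparse reduction $A_0$ at a place whose residue field has at most $P$ elements and characteristic prime to $M$. If there is an isogeny $\varphi\colon J(D)\ra A^k$ whose kernel is killed by $M$, then $k$ is bounded in terms of $g$, $M$ and $P$.
\end{prop}
\begin{proof}
Put $J=J(D)$ and $R=R(g,M)$. Let $\varphi'\colon A^k\ra J$ be the isogeny with $\varphi'\varphi=M$, and define the form $\beta$ as before. The variety $J$ has good reduction $J_0=\prod J(Z_i)$, and we may assume that $Z_1$ has positive genus. Let $F=\End^0(A_0)$. We use $\varphi$ to identify $\End^0(J)\subset\End^0(J_0)$ with $\Mat_k(\Q)\subset\Mat_k(F)$. Let $\varepsilon\in\End(J_0)$ be the projector onto $J(Z_1)$. Then $M\varepsilon\in\Mat_k(\mathcal{O}_F)$.

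\medskip

\emph{Step I: the matrix $\varepsilon$ is rational.}

\noindent The Rosati involution $t\mapsto\bar t$ of $F$ is complex conjugation under every embedding $\tau\colon F\ra\C$. The idempotent $\varepsilon$ is fixed by the Rosati involution of $J_0$. So each $\tau(\varepsilon)$ is an orthogonal projector for the hermitian form on $\C^k$ extending $\beta$, and has operator norm at most $1$.

For $t$ in the inverse different of $F$, put
\[
\eta_t=\Tr_{F/\Q}(tM\varepsilon)=M\sum_\tau\tau(t)\tau(\varepsilon)\in\Mat_k(\Z).
\]
The adjoint of $\eta_t$ with respect to $\beta$ is $\eta_{\bar t}$, which is also integral. Suppose that $\sum_\tau|\tau(t)|<1/M$. Then the integral self-adjoint matrix $\eta_{\bar t}\eta_t$ has all its eigenvalues in $[0,1)$. A non-empty product of its non-zero eigenvalues would lie in $(0,1)$, whereas the product of all of them is an integer. Hence $\eta_t=0$.

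Give $F\otimes\mathbb{R}$ the scalar product $\Tr(x\bar y)$, and let $\Pi$ be the orthogonal projection of $\mathcal{O}_F$ to the hyperplane of elements of trace zero. The lattice $2g\Pi$ consists of algebraic integers of trace zero. By sparseness, the non-zero vectors of $\Pi$ have length greater than $R/2g$. The dual lattice $\Pi^*$ is the trace zero part of the inverse different. By Mahler's transference theorem \cite[Chapter VIII, Section 5]{Ca}, the first minimum of $\Pi$ times the last minimum of $\Pi^*$ is at most $(2g-1)!$. So $\Pi^*$ contains $2g-1$ independent vectors $t$ of length less than $(2g)!/R$. They satisfy $\sum_\tau|\tau(t)|<1/M$.

It follows that $\Tr(t\varepsilon)=0$ for every $t\in F$ of trace zero. This means that the entries of $\varepsilon$ are rational.

\medskip

\emph{Step II: $J_0=J(Z_1)$.}

\noindent By Step I, $M\varepsilon\in\Mat_k(\Z)$. Composing with $\varphi$ and $\varphi'$, we see that $M^2\varepsilon$ is an endomorphism of $J$. Its reduction kills $J_0[M^2]$. The residue characteristic is prime to $M$, so it kills $J[M^2]$. Thus $\varepsilon$ is a non-zero symmetric idempotent of $\End(J)$. Since the theta divisor of $J$ is irreducible, $\varepsilon=1$.

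\medskip

\emph{Step III: counting points.}

\noindent This step is the argument of Tsfasman--Vl\u adu\c t and Serre (cf.\ \cite{Se}). Let $\F_q$ be the extension of the residue field generated by $A_0[M]$; then $q$ is bounded in terms of $g,M,P$. The variety $J_0$ is the quotient of $A_0^k$ by a subgroup of $A_0^k[M]$, so it is defined over $\F_q$. So is its polarization, which pulls back to the reduction of $\lambda\otimes M^2\beta$. By \cite[Appendix]{La}, the curve $Z_1$ has a model over $\F_q$ whose Jacobian is $J_0$ or its quadratic twist. Over $\F_{q^2}$ this Jacobian is isogenous to $A_0^k$.

Let $\alpha_1,\ldots,\alpha_{2g}$ be the Frobenius eigenvalues of $A_0$ over $\F_{q^2}$, of absolute value $q$. By Dirichlet's box principle there is $m$, with $1\leq m\leq 6^{2g}$, such that all $\alpha_j^m$ have argument in $[-\pi/3,\pi/3]$. Then
\[
0\leq|Z_1(\F_{q^{2m}})|=q^{2m}+1-k\sum_j\alpha_j^m\leq q^{2m}+1-kgq^m,
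\]
and so $k\leq q^m$.
\end{proof}

\begin{proof}[Proof of Theorem B \textup{(ii)}]
Let $M=c_0N^{12}$. Apply Lemma \ref{lem:frob} with $h=g$ and $R=R(g,M)$, choosing $\ell$ prime to $N$. The element $\gamma$ lies in the image of the Galois group on $A[\ell]$. By the Chebotarev theorem, $A$ has good and $R$-sparse reduction at infinitely many places. Part (i) and Proposition \ref{prop:genus} then bound $k$. For each $k$, the variety $J(D)$ is one of the finitely many quotients of $A^k$ by a subgroup of $A^k[M]$. Each of them has finitely many principal polarizations up to isomorphism \cite{NN}, and we conclude by the Torelli theorem.
\end{proof}

\subsection{Conclusion of the proof of Theorem A}
\label{subsec:conclusion}

We consider the following data over $\Q$:
\begin{itemize}
\item a geometrically irreducible variety $X$ with an \'etale map $\pi\colon X\ra\PP^r$;
\item a smooth geometrically irreducible divisor $\Delta\subset X$, with complement $X^\circ$;
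\item a family $\mathcal{C}\ra X$ of stable curves of genus $g\geq 4$, whose fibres are smooth over $X^\circ$ and irreducible with one node over $\Delta$.
\end{itemize}
The Jacobians of the normalized fibres form principally polarized abelian schemes over $X^\circ$ and over $\Delta$. We denote their topological monodromy groups by $G_{X^\circ}\subset\Sp_{2g}(\Z)$ and $G_\Delta\subset\Sp_{2g-2}(\Z)$.

By Hilbert's irreducibility theorem, for $u\in\PP^r(\Q)$ in a set of density one the fibre $\pi^{-1}(u)$ is a single closed point of $X^\circ$, of degree $\deg\pi$. We only consider such $u$. We write $K_u$ for the residue field, which we embed in $\Qb$ in any way, and $C_u$ for the corresponding curve over $K_u$.

\begin{lemma}
\label{lem:places}
Suppose that $G_{X^\circ}$ and $G_\Delta$ surject onto the symplectic groups modulo almost every prime. Let $M$ be a positive integer and let $R,\epsilon>0$. There is $P$ such that, for all $u$ in a set of lower density at least $1-\epsilon$:
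\begin{enumerate}
\item[(a)] at two places of different residue characteristics, $J(C_u)$ has toric rank one and geometrically simple abelian part;
\item[(b)] at a place with residue field $\F_p$, where $p\leq P$ and $p\nmid M$, it has good and $R$-sparse reduction.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(Y,h)$ be $(\Delta,g-1)$ or $(X^\circ,g)$. Choose $\ell$ and $\gamma$ as in Lemma \ref{lem:frob}, such that $G_Y$ surjects onto $\Sp_{2h}(\F_\ell)$. Over $\Q(\mu_\ell)$, the cover of $Y$ by symplectic level $\ell$ structures is then geometrically irreducible, and it is Galois with group $\Sp_{2h}(\F_\ell)$. Spread out all the data, and let $p\equiv 1\pmod\ell$ be a large prime. By the Chebotarev theorem over finite fields \cite[Section 9.7]{KS}, the number of points of $Y(\F_p)$ with Frobenius conjugate to $\gamma$ is
\[
\delta\,p^{\dim Y}+O(p^{\dim Y-1/2}),
\]
where $\delta>0$ and the implied constant do not depend on $p$. Let $\Omega_p\subset\PP^r(\F_p)$ be the image of this set of points. The fibres of $\pi$ have bounded cardinality, so $|\Omega_p|/|\PP^r(\F_p)|\geq\delta'/p$ for a constant $\delta'>0$.

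Suppose that $u$ reduces to $\pi(y)\in\Omega_p$, with $y$ one of the above points. By Hensel's lemma, $y$ lifts to a point of $X(\Z_p)$ over $u$. This gives a place of $K_u$ with residue field $\F_p$, at which $C_u$ reduces to $\mathcal{C}_y$. The Jacobian of the normalization of $\mathcal{C}_y$ is $R$-sparse.

For a finite set of primes, $\PP^r(\Q)$ is equidistributed in $\prod\PP^r(\F_p)$. Moreover $\sum 1/p$ diverges over the primes under consideration. So the density of those $u$ that reduce into $\Omega_p$ for at least two primes $p\leq P$ not dividing $M$ tends to $1$ as $P\ra\infty$. The two choices of $Y$ give (a) and (b).
\end{proof}

\begin{theorem}
\label{teo:family}
Suppose that $G_{X^\circ}$ and $G_\Delta$ have finite index, and that a very general complex fibre of $\mathcal{C}\ra X$ is solitary. Then $C_u$ is solitary for all $u\in\PP^r(\Q)$ in a set of density one.
\end{theorem}
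\begin{proof}
\emph{Step I: a common level.}

\noindent Let $U\subset\PP^r$ be a dense open set such that $X'=\pi^{-1}(U)$ is finite over $U$ and contained in $X^\circ$. As in \cite{Zy}, we apply Theorem \ref{teo:Zy} to the Weil restriction of the relative Jacobian from $X'$ to $U$. Its Tate module is induced from the representation $\rho'$ of $\pi_1(X')$ on the Tate module of the relative Jacobian. Hence, for $u$ in a set of density one, the Galois image of $J(C_u)$ over $K_u$ has bounded index in $\rho'(\pi_1(X'))$. The latter group contains the closure of $G_{X^\circ}$, which is open in $\Sp_{2g}(\Zh)$. Being topologically finitely generated, $\Sp_{2g}(\Zh)$ has only finitely many open subgroups of bounded index. So there is an integer $N$ such that $J(C_u)$ has level $N$ for all $u$ in a set of density one.

\medskip

\emph{Step II: finitely many types of isogenies.}

\noindent Fix $\epsilon>0$, and apply Lemma \ref{lem:places} with $M=c_0N^{12}$ and $R=R(g,M)$. The places in (a) are admissible, since $g-1\geq 3$. By Theorem B (i) and Proposition \ref{prop:genus}, there is $k_0$ such that the following holds for $u$ in a set $\mathcal{U}$ of lower density at least $1-\epsilon$. Whenever $J(D)$ is isogenous to $J(C_u)^k$, we have $k\leq k_0$ and
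\[
J(D)\simeq J(C_u)^k/H,\qquad H\subset J(C_u)^k[M].
\]
The polarization of $J(D)$ pulls back to $\lambda\otimes S$, where $\lambda$ is the polarization of $J(C_u)$ and $S$ is a positive definite symmetric integral matrix. Here $(\det S)^g=|H|\leq M^{2gk}$. By Hermite's finiteness theorem, after a change of basis in $\GL_k(\Z)$ the matrix $S$ belongs to a finite set independent of $u$.

\medskip

\emph{Step III: the exceptional locus.}

\noindent We now work over $\C$. For each $S$ in this finite set, let $X_S\ra X^\circ$ be the finite \'etale scheme of subgroups $H\subset J(\mathcal{C}_x)^k[M]$ such that $\lambda\otimes S$ descends to a principal polarization of the quotient. It has a morphism to $A_{gk}$. Let $W$ be a component of $X_S$, and let $W_0\subset W$ be the constructible set of points mapped to Jacobians of curves.

If $W_0$ is dense, it contains the very general points of $W$. By hypothesis, we then have $k=1$, and the map $W\ra A_g$ agrees with the period map of $\mathcal{C}$ on a dense subset, hence everywhere. By the Torelli theorem, a curve arising from a point of $W$ over $x$ is isomorphic to $\mathcal{C}_x$.

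If $W_0$ is not dense, its image in $\PP^r$ lies in a proper closed subset, whose rational points have density zero. We remove these finitely many subsets from $\mathcal{U}$. For all remaining $u$ the curve $C_u$ is solitary. Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem A]
For (i), let $X\subset\mathbb{A}^{2g+2}\subset\PP^{2g+2}$ be the open set of monic polynomials $f$ of degree $2g+2$ with at least $2g+1$ distinct roots, and let $\mathcal{C}$ be the family $y^2=f(x)$. The divisor $\Delta$ consists of the polynomials $(x-a)^2f_1(x)$, and the normalized fibres over it are the curves $y^2=f_1(x)$. Both monodromy groups have finite index by \cite{AC}. Theorems \ref{teo:GS} and \ref{teo:family} give a set of density one in $\PP^{2g+2}(\Q)$, that is, among primitive coefficient vectors. The complex curve $y^2=f(x)$ does not change when $f$ is multiplied by a constant, and the vectors of content greater than $m$ have upper density tending to $0$ as $m\ra\infty$. This proves (i).

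For (ii), a general irreducible stable curve of genus $g\geq 4$ with one node has no non-trivial automorphism. So the generic point of the corresponding boundary divisor of $\overline{M}_g$ has a smooth open neighbourhood $X$, defined over $\Q$, which carries a universal family. After shrinking $X$, its boundary $\Delta$ is smooth and consists of irreducible curves with one node, and there is an \'etale map $X\ra\mathbb{A}^{3g-3}$. Both monodromy groups have finite index, because $X^\circ$ dominates $M_g$ and $\Delta$ dominates $M_{g-1}$. We apply Theorems \ref{teo:GS} and \ref{teo:family} again. A set of density one is Zariski dense, so (ii) holds with $d=\deg\pi$.
\end{proof}

\section{Curves with maximal Galois image}
\label{sec:maximal}

When $N=k=1$, Proposition \ref{prop:coset} can be replaced by a sharp argument with theta groups.

\begin{theorem}
\label{teo:criterion}
Let $C$ be a curve over a number field such that the Galois image of $J(C)$ contains $\Sp_{2g}(\Zh)$. Suppose that, at two places of different residue characteristics, the geometric semi-abelian reduction of $J(C)$ has non-zero toric part, and its abelian part has a simple factor of dimension at least $4$. Then every complex curve $D$ with $J(D)$ isogenous to $J(C)$ is isomorphic to $C$.
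\end{theorem}
\begin{proof}
We use the notation of Section \ref{sec:main}, with $A=J(C)$, $k=1$ and $n=0$. The pull-back $\varphi^*\lambda$ is $m$ times the polarization of $J$ for a positive integer $m$, and $\beta=1/m$. By the Torelli theorem it suffices to show that $m=1$. Suppose that $\ell^a$ divides $m$ exactly, with $a\geq 1$. Among the two given places, choose one of residue characteristic different from $\ell$.

Let $w\in\Lambda^t$ be primitive. Since $\varphi$ generates $\Hom(J,A)$, the lattice $L$ contains a primitive vector of $\Lambda$. The group $\Gamma=\Sp(\Lambda)$ is transitive on such vectors. Replacing $D$ by a conjugate, we may therefore assume $\pr{L}{w}=\Z_\ell$. Then some indecomposable $\chi$ is represented by a vector $y$ for which $y(w)$ is a unit. Put $\bar\Lambda=\Lambda^f/\Lambda^t$, a lattice containing $T_\ell B$. Proposition \ref{prop:conj} gives
\begin{equation}
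\label{eq:bigcoset}
c(\chi)+\bar\Lambda/T_\ell B\subset\Sigma(B).
\end{equation}

Some component $Z_i$ has genus $h\geq 4$. By \cite{KL}, it carries a line bundle $\mathcal{N}$ of degree $h-1$ with $h^0(\mathcal{N})\geq 2$. Then $\mathcal{N}(P-Q)$ has a non-zero section for all $P,Q$, so $Z_i-Z_i$ lies in a translate of the theta divisor of $J(Z_i)$. Hence $\Sigma(B)$ lies in an effective divisor $\Theta$ defining the principal polarization of $B$.

The dual of $\bar\Lambda$ with respect to $e$ is $\ell^a\bar\Lambda$, and $T_\ell B$ is self-dual. So $\ell^a\bar\Lambda\subset T_\ell B$. Let $f\colon B_1\ra B$ be the isogeny of $\ell$-power degree with $T_\ell B_1=\ell^a\bar\Lambda$, and let $\mathcal{L}=f^*\mathcal{O}(\Theta)$. The kernel of the polarization defined by $\mathcal{L}$ is
\[
K(\mathcal{L})=\bar\Lambda/\ell^a\bar\Lambda=B_1[\ell^a].
\]
Thus $\mathcal{L}$ is the $\ell^a$-th power of an ample line bundle, and it has no base points \cite[Sections 17 and 23]{Mu2}.

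On the other hand, \eqref{eq:bigcoset} shows that $f^*\Theta$ contains a coset of $K(\mathcal{L})$. The sections of $\mathcal{L}$ vanishing on this coset form a non-zero subspace, which is stable under the theta group. That group acts irreducibly on $H^0(\mathcal{L})$ \cite[Section 1]{Mu1}. So all sections vanish on the coset, a contradiction.
\end{proof}

\begin{cor}
\label{cor:plane}
Let $d\geq 6$ be even. For a density one set of plane curves $C$ of degree $d$ over $\Q$, every complex curve with Jacobian isogenous to $J(C)$ is isomorphic to $C$.
\end{cor}
\begin{proof}
Let $X\subset\PP^r$ be the open set of plane curves of degree $d$ that are smooth or have a single node, and let $\Delta$ be the nodal locus. By \cite{Be}, $G_{X^\circ}=\Sp_{2g}(\Z)$, so the arithmetic monodromy group over $\Q$ is $\GSp_{2g}(\Zh)$. For such a family with $g\geq 3$, the fibres with Galois image $\GSp_{2g}(\Zh)$ have density one \cite[Theorem 1.1]{LSTX}.

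The normalizations of the curves with a node at a given point are the general members of a very ample linear system on the blow-up of $\PP^2$ at that point. This surface is simply connected, so $G_\Delta$ is Zariski dense in $\Sp_{2g-2}$ \cite[Section 4.4]{De}. By \cite{MVW}, it surjects modulo almost every prime. Lemma \ref{lem:places} (a) now provides the two places required by Theorem \ref{teo:criterion}, for a set of curves of density one.
\end{proof}

\subsection{Some remarks on the hypotheses}

The curves produced in Theorem A have simple Jacobians. They therefore satisfy the conclusion of \cite[Theorem 1.1]{GS} in its original form: if $J(C)^k$ is isogenous to $J(D_1)\times\cdots\times J(D_n)$, with all $D_i$ of positive genus, then $n=k$ and every $D_i$ is isomorphic to $C$.

The dimension bound in the definition of an admissible place is needed for our argument, because $Z-Z=J(Z)$ in genus at most $2$. It is the reason why Theorem B applies only when $g\geq 4$. We do not know whether the conditions on the reduction can be removed from Theorem \ref{teo:criterion} for $g\geq 4$.

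\end{document}
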